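# Hilbert's third problem in even dimensions, and stability for higher scissors congruence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malkiewich identified scissors congruence $K$-theory with a Thom spectrum, and so reduced its homotopy groups to group homology. In Euclidean geometry even $\pi_0$ had been determined only up to dimension four. We determine it in every even dimension: volume and the Dehn invariants are complete invariants, and we find all relations among them. We also prove a stability theorem in every degree for the bottom row of the homology spectral sequence, and compute its stable value in terms of spherical scissors congruence.

## 1. Introduction

All groups are discrete. Unmarked tensor products and exterior powers are over $\mathbb R$, and $\Omega^p=\Omega^p_{\mathbb R/\mathbb Q}$. The symbol $\operatorname{Sym}$ denotes the free graded-commutative algebra.

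Let $K_i(E^n)$ be Zakharevich's scissors congruence groups of Euclidean $n$-space, so that $K_0(E^n)=\mathcal P(E^n)$ is the classical group. Let $\widetilde K_i(S^{n-1})$ be the reduced spherical groups of [Ma]. The group $\widetilde K_0(S^{n-1})=\widetilde{\mathcal P}(S^{n-1})$ is the spherical scissors congruence group modulo suspensions. Put
$$\mathcal S_m=\mathbb R\otimes_{\mathbb Z}\widetilde{\mathcal P}(S^{2m-1}),\qquad \mathcal S_0=\mathbb R,\qquad \mathcal S=\bigoplus_m\mathcal S_m .$$

For a face $F$ of a simplex $P$, let $\theta(F,P)$ be the spherical simplex of unit vectors normal to $F$ that point into $P$. The **Dehn invariants** [Sa1] are given on simplices by
$$D_m:\mathcal P(E^n)\to\mathcal S_m,\qquad D_m(P)=\sum_{\operatorname{codim}F=2m}\operatorname{vol}(F)\otimes\theta(F,P)\qquad(0\le 2m<n).$$
Thus $D_0$ is volume and $D_1$ is Dehn's original invariant.

For an angle $\alpha$, write $d\alpha=\cos\alpha\,d(\sin\alpha)-\sin\alpha\,d(\cos\alpha)\in\Omega^1$. Define
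$$J:\mathcal S_m\to\Omega^1\otimes\mathcal S_{m-1},\qquad J(t\otimes\Sigma)=\sum_e t\,d\alpha_e\otimes\theta(e,\Sigma).$$
Here $e$ runs over the edges of the spherical simplex $\Sigma$, and $\alpha_e$ is the length of $e$. On $\mathcal S_0$ we set $J=0$.

### Previous results

Sydler [Sy] proved that $D_0$ and $D_1$ are complete invariants in dimension three. Jessen [Je1, Je2] identified the image of $D_1$ with $\ker J$ and extended the result to dimension four. Dupont and Sah [DS] gave a homological proof. Completeness has remained open in every dimension $n\ge5$; see the introductions of [Ma] and [KLMMS]. Goncharov [Go, Conjecture 1.1] conjectured a homological refinement.

Malkiewich's Thom spectrum theorem [Ma, Theorems 1.5–1.7] gives
$$K_i(E^n)\cong H_i\big(\mathbb R^n\rtimes O(n);\operatorname{Pt}(E^n)^t\big),\tag{1}$$
where $\operatorname{Pt}(E^n)^t$ is the module of polytopes. He computes these groups for $n=1$. For $n=2$ they are expressed through the homology of $O(2)$ in [KLMMS]. That paper also records Zakharevich's conjecture that $K_1(E^n)=0$.

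### New results

The group of polytopes in $V=\mathbb R^n$ modulo cutting and translation splits as $\bigoplus_{q=1}^n\mathcal P_q(V)$. Dilation by a positive integer $N$ acts on $\mathcal P_q$ by $N^q$, and we call $q$ the *weight*.

**Theorem A.** Let $n\ge1$ and $D=(D_m)_{0\le 2m<n}$.

1. If $n$ is even, then $D$ is an isomorphism
$$K_0(E^n)\;\xrightarrow{\ \cong\ }\;\bigoplus_{0\le 2m<n}\ker\big(J:\mathcal S_m\to\Omega^1\otimes\mathcal S_{m-1}\big).$$
In particular, **two Euclidean polytopes of the same even dimension are scissors congruent if and only if their volumes and Dehn invariants agree.**
2. If $n$ is even, every polytope in $E^n$ is scissors congruent to a right prism $[0,1]\times Q$.
3. If $n$ is odd, the image of $D$ is given by the same formula. Its kernel lies in weight one and equals the kernel of the prism map $\mathcal P(E^n)\to\mathcal P(E^{n+1})$.
4. For $m\ge1$, the maps $\omega\otimes s\mapsto\omega\wedge Js$ give an exact sequence
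$$0\to\ker(J|_{\mathcal S_m})\to\mathcal S_m\to\Omega^1\otimes\mathcal S_{m-1}\to\cdots\to\Omega^m\to0 .$$

For higher degrees, put
$$\mathcal E_i(q,m)=H_i\big(O(q+2m);\mathcal P_q(\mathbb R^{q+2m})\big).$$
The element $-1\in O(n)$ acts on $\mathcal P_q$ by $(-1)^{n-q}$, so weights of the other parity have no homology. The Hochschild–Serre edge map of (1) is therefore a map
$$K_i(E^n)\to\bigoplus_{q+2m=n,\ q\ge1}\mathcal E_i(q,m).\tag{2}$$
It is bijective for $i=0$ and surjective for $i=1$.

Let $\mathcal K=\bigoplus_{i,m}\mathbb R\otimes_{\mathbb Z}\widetilde K_i(S^{2m-1})$, whose part with $m=0$ is $\mathbb R$. It is a graded-commutative algebra (§4). For odd $p$, we construct in §5 a surjection $\mathbb R\otimes_{\mathbb Z}\widetilde K_{p-1}(S^1)\to\Omega^p$. Choose a subspace $Z_p$ that maps isomorphically, and put $Z=\bigoplus_{p\text{ odd}}Z_p\subset\mathcal K$.

**Theorem B.**

1. The prism map $\mathcal E_i(q,m)\to\mathcal E_i(q+1,m)$ is surjective for $i\le q-1$ and bijective for $i\le q-2$.
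2. Let $\mathcal E_i(\infty,m)$ be the colimit. The Dehn invariants extend to all degrees, and together with the inclusion of $Z$ they induce an isomorphism of bigraded algebras
$$\mathcal E_*(\infty,*)\otimes\operatorname{Sym}(Z)\;\cong\;H_*(O(\infty);\mathbb R)\otimes\mathcal K .$$

Thus for $i\le q-2$, the group $\mathcal E_i(q,m)$ is the $(i,m)$ part of $H_*(O(\infty);\mathbb R)\otimes\mathcal K/(Z)$.

**Corollary C.**

1. For $q\ge2$, the cobar complex of the $\mathcal S$-comodule $\bigoplus_m\mathcal E_0(q,m)$ has cohomology $\Omega^p$ in degree $p$, concentrated in grading $m=p$. This is the real case of Goncharov's conjecture in every weight other than one.
2. If $n$ is even and $K_1(E^n)=0$, then $\widetilde K_1(S^{2m-1})\otimes_{\mathbb Z}\mathbb Q=0$ whenever $2m<n$.

**Limits.** We do not prove that $D$ is injective in weight one for odd $n\ge5$. We do not determine the kernel of (2) for $i>0$. The answers are expressed through the spherical groups, in which the Dehn invariants take their values.

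**Method and credit.** The new ingredient is the connectivity theorem of §3. It gives a stability range independent of $m$, although the coefficients have polynomial degree $2m$. Several ideas come from earlier work:

- Dupont and Sah [DS] used stability and Hochschild homology in dimensions three and four.
- The bar-construction viewpoint is that of Cathelineau [Ca]; see also [CZ, KKMMW].
- Deducing stability from a vanishing line for a bar construction follows [GKRW].
- The stable calculation in §5 uses the method of Djament and Vespa [DV, Dj]. We include a proof because we need products and explicit maps.

## 2. Results used

Let $B\subseteq V$ be finite-dimensional real vector spaces. Let $G$ be a functor from the poset of subspaces of $V$ to vector spaces or chain complexes. Define
$$\mathsf C(B,V;G)_p=\bigoplus_{B\subseteq U_0\subsetneq\cdots\subsetneq U_p=V}G(U_0).$$
The differential is the alternating sum of the deletions of $U_i$ for $i<p$. We use the following observation repeatedly.

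$(*)$ Suppose $B\subseteq B'\ne V$. Suppose $G$ is constant on the subspaces containing $B'$ and zero on the other subspaces containing $B$. Then $\mathsf C(B,V;G)$ is acyclic, since it is the relative chain complex of two posets with least element $B'$.

**(F1) Translation scissors congruence** ([JT], [Sa1], [Du1], [Du2, Chapter 4]). Let $V$ be oriented of dimension $n$, and let $1\le q\le n$. The homology of $\mathsf C(0,V;\Lambda^q)$ is concentrated in degree $n-q$. The Hadwiger invariants identify it with $\mathcal P_q(V)$, equivariantly for $GL(V)$ up to the orientation character.

Explicitly, a simplex $P$ maps to a sum over its flags of faces $F_q\subset\cdots\subset F_n=P$. Each term is the corresponding flag of linear subspaces, with coefficient the volume $q$-vector of $F_q$. This vector is oriented so that, followed by the successive inward directions, it gives the orientation of $V$.

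**(F2) Spherical scissors congruence** (Solomon–Tits; [Du2, Chapter 3]; [Ma, Theorem 1.9]). Consider the real chain complex of flags $0=U_0\subsetneq\cdots\subsetneq U_p=\mathbb R^n$, whose differential deletes inner terms. It has homology only in degree $n$, namely the Steinberg module $\operatorname{St}$. Moreover,
$$\mathbb R\otimes_{\mathbb Z}\widetilde K_i(S^{n-1})\cong H_i(O(n);\operatorname{St}\otimes\det).$$
For $i=0$, a spherical simplex corresponds to its oriented apartment class.

**(F3) Sah's stability theorem** ([Sa2]; [Du2, Chapter 9]). We have $H_i(O(p),O(p-1))=0$ for $i<p$.

**(F4) Zylev's theorem** [Zy]. Polytopes with the same class in $\mathcal P(E^n)$ are scissors congruent.

## 3. A connectivity theorem

Let $\dim V=n$. No inner product is used in this section.

An *interval* is a pair $I=[U,U']$ of subspaces $U\subseteq U'\subseteq V$. Order intervals by declaring $[U,U']\le[T,T']$ when $T\subseteq U$ and $U'\subseteq T'$. A *system* is a functor from this poset to real vector spaces.

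For a system $F$, let $\mathsf T(F)$ be the total complex of the double complex whose $(a,c)$ term is $\bigoplus F[U_0,U_0']$, summed over the chains
$$0=U_a\subsetneq\cdots\subsetneq U_0\subseteq U'_0\subsetneq\cdots\subsetneq U'_c=V.$$
The two differentials are the alternating sums of the deletions of $U_i$ for $i<a$, and of $U'_i$ for $i<c$. The functor $\mathsf T$ is exact. Call $F$ *acyclic* if $\mathsf T(F)$ is acyclic.

We study the systems
$$F^j[U,U']=F_V^j[U,U']=\det U\wedge\Lambda^{j-\dim U}U'\ \subseteq\ \Lambda^jV .$$
They are a form of the fixed-point sheaves of Ronan and Smith [RS].

**Theorem 3.1.** For all $j$, we have $H_i\mathsf T(F_V^j)=0$ for $i\le n-2$.

The proof shows that a nonzero class in degree $n-2$ would give a nonzero quotient of some $\mathcal P_1(T)$, with $\dim T\ge2$, on which transvections act locally unipotently. No such quotient exists.

### Two formal lemmas

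Put $[U,U']\cap[T,T']=[U+T,U'\cap T']$. A functor evaluated on this is understood to be zero when it is not an interval.

**Lemma 3.2.** Let $I_0\ne[0,V]$, and let $G$ be a functor on the intervals $\le I_0$. Then the system $I\mapsto G(I\cap I_0)$ is acyclic.

*Proof.* For the system represented by $[T,T']$, the complex $\mathsf T$ is a tensor product of two complexes. By $(*)$ and its dual, one factor is acyclic if $T'\ne V$, and the other is acyclic if $T\ne0$.

The operation $G\mapsto G(-\cap I_0)$ is exact. It takes the functor represented by $I_1\le I_0$ to the system represented by $I_1$. Now resolve $G$ by sums of representable functors. ∎

**Lemma 3.3.** Let $F$ be a system, and let $G$ be a functor of $U'$ alone. Then $\mathsf T(F\otimes G)$ is naturally quasi-isomorphic to a complex with an increasing filtration whose graded pieces are
$$\operatorname{gr}_b=\bigoplus_{\dim B=b}\mathsf T(F|_B)\otimes\mathsf C(B,V;G),\qquad 0\le b\le n.$$
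Here $F|_B$ is the restriction of $F$ to intervals in $B$.

*Proof.* Let $\Phi(U')$ be the complex of chains $0=U_a\subsetneq\cdots\subsetneq U_0\subseteq U'$ with coefficients $F[U_0,U']$. Then
$$\mathsf T(F\otimes G)=\mathsf C(0,V;\Phi\otimes G),\qquad \mathsf T(F|_B)=\mathsf C(0,B;\Phi).$$
Replace $\Phi(U')$ by its bar resolution $\bigoplus_{X_0\subsetneq\cdots\subsetneq X_p\subseteq U'}\Phi(X_0)$, and filter by $\dim X_p$. ∎

### Restriction to a hyperplane

We prove Theorem 3.1 by induction on $n$, and for fixed $n$ by induction on $j$. There is nothing to prove for $n\le1$.

For $n\ge1$, the systems $F^0$ and $F^n$ are represented by $[0,0]$ and $[V,V]$, so they are acyclic.

For $j=1$ and $n\ge2$, the part of $\mathsf T(F^1)$ with $U_0=0$ is $\mathsf C(0,V;\Lambda^1)$. The quotient is a sum over lines $L$ of shifts of $\mathsf C(L,V;L)$, which are acyclic by $(*)$. So this case follows from (F1).

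From now on assume $n\ge3$, and that the theorem holds in smaller dimensions.

Fix a hyperplane $W\subset V$ and $j\ge1$. Put $G^j(I)=F^j(I\cap[0,W])$ and $\overline{U'}=U'/(U'\cap W)$. Let $F^{j,W}\subseteq F^j$ be the subsystem that equals $F^j$ when $U\subseteq W$ and is zero otherwise. Wedge product gives a map of short exact sequences of systems:
$$\begin{array}{ccccccccc}
0&\to&(U'\cap W)\otimes G^{j-1}&\to&U'\otimes G^{j-1}&\to&\overline{U'}\otimes G^{j-1}&\to&0\\
&&\downarrow&&\downarrow&&\|\\
0&\to&G^j&\to&F^{j,W}&\to&\overline{U'}\otimes G^{j-1}&\to&0.
\end{array}$$
The left terms are acyclic by Lemma 3.2. Hence
$$\mathsf T(U'\otimes G^{j-1})\xrightarrow{\ \simeq\ }\mathsf T(F^{j,W})\xrightarrow{\ \simeq\ }\mathsf T(\overline{U'}\otimes G^{j-1}).\tag{3}$$

**Lemma 3.4.** For $i\le n-2$, the map $H_i\mathsf T(F^{j,W})\to H_i\mathsf T(F^j)$ is surjective. Consequently, so is the wedge map $H_i\mathsf T(U'\otimes F^{j-1})\to H_i\mathsf T(F^j)$.

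*Proof.* The complex $\mathsf T(F^j/F^{j,W})$ is spanned by the chains with $U_0\not\subseteq W$. Let $\mathsf T'$ be the subcomplex in which no $U_i$ is a line outside $W$. The quotient by $\mathsf T'$ is
$$\bigoplus_{L\not\subseteq W}L\otimes\mathsf T(F^{j-1}_{V/L})[1],$$
summed over lines $L$. By induction it has no homology in degrees $\le n-2$.

Filter $\mathsf T'$ by $\dim U_0+c$. The associated graded complex is a sum of shifted reduced chain complexes, with constant coefficients, of the posets
$$\{X\subsetneq U_0: X\cap W\neq0\},\qquad U_0\not\subseteq W,\quad\dim U_0\ge2.$$
These posets are contractible through $X\supseteq X\cap W\subseteq U_0\cap W$. So $\mathsf T'$ is acyclic, which proves the first assertion. The second follows from (3), since $G^{j-1}\subseteq F^{j-1}$. ∎

For a subspace $X\subseteq V$, let $X^\circ\subseteq V^*$ be its annihilator. For a line $\ell=\mathbb Rv$ and $\psi\in\ell^\circ$, let $t_\psi(x)=x+\psi(x)v$. These transvections form an abelian group isomorphic to $\ell^\circ$.

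**Lemma 3.5.** Let $1\le j\le n-1$, let $z\in H_{n-2}\mathsf T(F^j)$, and let $\ell$ be a line. There are finitely many subspaces $Y_1,\dots,Y_r\subseteq\ell^\circ$, each of dimension at least $n-j-1$, such that
$$\prod_{s=1}^r(t_{\psi_s}-1)\,z=0\qquad\text{whenever }\psi_s\in Y_s\text{ for all }s.$$

*Proof.* We first prove the dual statement. Let $W=\ker\phi$ be a hyperplane. By Lemma 3.4 and (3), the group $H_{n-2}\mathsf T(F^j)$ is a quotient of $H_{n-2}\mathsf T(\overline{U'}\otimes G^{j-1})$, equivariantly for the stabilizer of $W$. Represent $z$ by a cycle in the latter complex.

Each of the finitely many nonzero terms of this cycle has $U_0\subseteq W$ and $\dim(U_0'\cap W)\ge j-1$. Such a term is fixed by $x\mapsto x+\phi(x)w$ for every $w\in U'_0\cap W$. Indeed, this map preserves each $U_i'$ and acts trivially on $W$ and $V/W$.

These transvections commute. Choose one, $g$, for each term. Then the product of the elements $g-1$ kills the cycle.

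Now apply this to $V^*$, with hyperplane $\ell^\circ$ and with $n-j$ in place of $j$. The isomorphism $\Lambda^jV\cong\Lambda^{n-j}V^*\otimes\det V$ carries $F_V^j[U,U']$ onto $F^{n-j}_{V^*}[(U')^\circ,U^\circ]\otimes\det V$. It therefore identifies the two complexes, and the lemma follows. ∎

### Proof of Theorem 3.1

Let $2\le j\le n-1$, and assume the theorem for $F_V^{j-1}$. For a vector space $T\ne0$, put $\mathcal L(T)=H_{\dim T-1}\mathsf C(0,T;\Lambda^1)$.

**Step 1: reduction to a single degree.** Apply Lemma 3.3 to $F^{j-1}$ and $G(U')=U'$.

For $B\ne V$, the map $\mathsf C(B,V;\Lambda^1)\to\mathsf C(0,V/B;\Lambda^1)$ is a quasi-isomorphism by $(*)$. By (F1), its only homology is $\mathcal L(V/B)$, in degree $n-b-1$. The graded pieces therefore behave as follows.

- If $b\le j-1$, then $\operatorname{gr}_b$ is acyclic.
- If $j\le b\le n-1$, then $\operatorname{gr}_b$ has no homology below degree $(b-1)+(n-b-1)=n-2$.
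- If $b=n$, then $\operatorname{gr}_b$ has no homology below degree $n-1$, by induction on $j$.

Lemma 3.4 now gives $H_i\mathsf T(F^j)=0$ for $i<n-2$.

Suppose that $\mathcal Q=H_{n-2}\mathsf T(F^j)$ is nonzero. Take the least $b$ for which $H_{n-2}$ of the $b$-th filtration stage has nonzero image in $\mathcal Q$. The previous stage has $H_{n-3}=0$, so this map factors through $H_{n-2}(\operatorname{gr}_b)$. Hence, for some subspace $B$ of dimension $b$ with $j\le b\le n-1$, we obtain a nonzero map
$$\rho:H_{b-1}\mathsf T(F_B^{j-1})\otimes\mathcal L(V/B)\to\mathcal Q .$$
It is equivariant for the stabilizer of $B$. We show that $\rho=0$, which is a contradiction.

**Step 2: the case $b=n-1$.** Choose a line $L$ complementary to $B$. Put $F'=F^{j-1}(-\cap[0,B])$ and $G'(U')=L\cap U'$.

In the filtration of Lemma 3.3 for $F'\otimes G'$, the pieces of index less than $n-1$ are acyclic by $(*)$. The summand indexed by $B$ is $\mathsf T(F_B^{j-1})\otimes L$. It maps quasi-isomorphically to the corresponding summand in Step 1. So the image of $\rho$ lies in the image of $H_{n-2}\mathsf T(F'\otimes G')$.

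Wedge product sends $F'\otimes G'$ into $F^j(-\cap[L,V])$, which is acyclic by Lemma 3.2. Hence $\rho=0$.

**Step 3: unipotence.** Now let $b\le n-2$. Take $z\in\operatorname{im}\rho$ and a line $\ell\not\subseteq B$. We claim that for each $\psi\in(B+\ell)^\circ$, some power of $t_\psi-1$ kills $z$.

Let $\mathfrak a$ be the annihilator of $z$ in the commutative group algebra $\mathbb R[\ell^\circ]$, and let $\mathfrak p\supseteq\mathfrak a$ be a prime ideal. The set $\{\psi:t_\psi-1\in\mathfrak p\}$ is a subgroup of $\ell^\circ$. Let $X$ be the largest real subspace it contains. The radical of $\mathfrak a$ is the intersection of all such primes, so it suffices to show that $(B+\ell)^\circ\subseteq X$.

For $u\in\operatorname{Hom}(V/(B+\ell),B)$, the automorphism $1+u$ acts trivially on $B$ and on $V/B$. It therefore fixes $z$. It conjugates $t_\psi$ to $t_{\psi-\psi u}$, so this substitution preserves $\mathfrak a$.

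Take $Y_1,\dots,Y_r$ from Lemma 3.5. Since $\mathfrak p$ is prime, for every $u$ there is an $s$ such that
$$\psi-\psi u\in X\quad\text{for all }\psi\in Y_s.\tag{4}$$
For fixed $s$, the solutions $u$ of (4) form an affine subspace, possibly empty. A real vector space is not a finite union of proper affine subspaces. So a single $s$ satisfies (4) for all $u$. For this $s$ we have $Y_s\subseteq X$, and $\psi u\in X$ for all $\psi\in Y_s$ and all $u$.

If some $\psi\in Y_s$ is nonzero on $B$, then the forms $\psi u$ exhaust $(B+\ell)^\circ$. Otherwise $Y_s\subseteq(B+\ell)^\circ$, and equality holds because
$$\dim Y_s\ge n-j-1\ge n-b-1=\dim(B+\ell)^\circ .$$
In both cases $(B+\ell)^\circ\subseteq X$, which proves the claim.

**Step 4: dilation.** Write $V=B\oplus T$, where $k=\dim T\ge2$. Fix $x\in H_{b-1}\mathsf T(F_B^{j-1})$. The map $\rho(x\otimes-):\mathcal L(T)\to\mathcal Q$ is $GL(T)$-equivariant. By Step 3, every transvection of $T$ acts locally unipotently on its image.

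By (F1), $\mathcal L(T)\cong\mathcal P_1(T)$ is generated by the classes of simplices. Let $\delta\in\mathcal Q$ be the image of the class of $\Delta=\operatorname{conv}(0,e_1,\dots,e_k)$, where $e_1,\dots,e_k$ is any basis of $T$.

Let $d_i(N)$ multiply $e_i$ by $N$ and fix the other basis vectors. Let $g_i$ be the transvection that fixes $e_i$ and sends $e_l$ to $e_l-e_i$ for $l\neq i$. Subdividing the edge $[0,Ne_i]$ cuts $d_i(N)\Delta$ into translates of $\Delta,g_i\Delta,\dots,g_i^{N-1}\Delta$. Therefore
$$d_i(N)\delta=\sum_{a=0}^{N-1}g_i^a\delta=\sum_{a\ge0}\binom N{a+1}(g_i-1)^a\delta .$$
By unipotence, this is a polynomial in $N$ without constant term.

Taking $N$ to be the powers of $2$, we see that $\prod_{a=1}^{c}(d_i(2)-2^a)$ kills $\delta$ for some $c$. The operators $d_i(2)$ commute. So $\delta$ is a sum of eigenvectors of their product, with eigenvalues $2^a$ where $a\ge k\ge2$.

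But this product is the scalar $2\in GL(T)$, which acts on $\mathcal L(T)$ by $2$. Hence $\delta=0$, and so $\rho=0$. ∎

## 4. Stability

### A commutative model

Let $\mathcal G$ be the groupoid of finite-dimensional Euclidean vector spaces and isometries. Functors from $\mathcal G$ to real chain complexes have the product
$$(X\boxtimes Y)(V)=\bigoplus_{U\subseteq V}X(U)\otimes Y(U^\perp).$$
Its unit $\mathbf 1$ is supported at $V=0$. The exterior algebra $\Lambda(V)$ is an algebra for $\boxtimes$. It has augmented subalgebras $\Lambda^0$ and $\det$, where $\det(V)=\Lambda^{\dim V}V$.

Let $\mathcal B(V)$ be the set of unordered decompositions of $V$ into orthogonal lines. Let $\mathsf R(V)$ be the normalized real chain complex of the contractible simplicial set $[p]\mapsto\mathcal B(V)^{p+1}$. Stabilizers are finite, so $\mathsf R(V)$ is a projective resolution of $\mathbb R$ over $O(V)$. Define
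$$\textstyle\int X=\operatorname{colim}_{V\in\mathcal G}\mathsf R(V)\otimes X(V).$$
Its homology is $\bigoplus_nH_*(O(n);X(\mathbb R^n))$.

Union of decompositions and the shuffle map give strictly associative and commutative pairings $\mathsf R(U)\otimes\mathsf R(W)\to\mathsf R(U\oplus W)$. The resulting map $\int X\otimes\int Y\to\int(X\boxtimes Y)$ is a quasi-isomorphism by Shapiro's lemma. Hence $\int$ commutes with bar constructions up to natural quasi-isomorphism. We use normalized bar constructions throughout.

The element $-1$ acts trivially on $\mathsf R(V)$, so odd exterior powers contribute zero. Therefore $\mathbf M=\int\Lambda$ is a commutative differential graded algebra. It has summands $\mathbf M_{q,m}$, for $q,m\ge0$, with
$$H_*(\mathbf M_{q,m})=H_*\big(O(q+2m);\Lambda^{2m}\mathbb R^{q+2m}\big).$$
It contains the subalgebras $\mathbf O=\int\Lambda^0=\mathbf M_{*,0}$ and $\mathbf A=\int\det=\mathbf M_{0,*}$. Let $\sigma$ be the element $1\in\mathbf M_{1,0}=\mathbb R$.

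Put
$$\mathbf E=\operatorname{Bar}(\mathbf M,\mathbf A,\mathbb R),\qquad\mathbf S=\operatorname{Bar}(\mathbb R,\mathbf A,\mathbb R),\qquad\mathbf N=\operatorname{Bar}(\mathbb R,\mathbf O,\mathbf E).$$
Under the shuffle product, $\mathbf E$ and $\mathbf S$ are commutative algebras. Deconcatenation makes $\mathbf S$ a Hopf algebra and $\mathbf E$ a right comodule. The projection $\mathbf M\to\mathbf O$ induces an algebra map
$$\mathbf D:\mathbf E\to\mathbf O\otimes\mathbf S .$$
On a summand of grading $m$, we write $\pi_i=H_{i+2m}$.

**Lemma 4.1.**

1. We have $\pi_*\mathbf S=\mathcal K$. On $\pi_0\mathbf S=\mathcal S$, the coproduct sends a simplex $\Sigma$ to $\sum_F F\otimes\theta(F,\Sigma)$. The sum is over the odd-dimensional faces, including the empty face.
2. For $q\ge1$, we have $\pi_i\mathbf E_{q,m}=\mathcal E_i(q,m)$. Multiplication by $\sigma$ is the prism map, and $\pi_0\mathbf D=D_m$.
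3. We have $\pi_i\mathbf N_{q,m}=0$ for $i<q-1$.

*Proof.* Ordered orthogonal decompositions of $V$ are the same as flags in $V$.

(1) The complex $\operatorname{Bar}(\mathbf 1,\det,\mathbf 1)(V)$ is the flag complex of (F2) tensored with $\det V$. The oriented apartment class of $\Sigma$ is
$$h(\Sigma)=\sum[\nu_1|\cdots|\nu_n].$$
The sum is over the complete flags of faces of the cone on $\Sigma$, and the $\nu_i$ are the successive inward unit normals. Splitting a flag at a face gives the coproduct formula. Cones of odd dimension contribute zero after applying $\int$.

(2) The part of $\operatorname{Bar}(\Lambda,\det,\mathbf 1)(V)$ of exterior degree $n-q$ is indexed by flags $U_0\subsetneq\cdots\subsetneq U_p=V$. Its coefficients are $\Lambda^{\dim U_0-q}U_0\wedge\det U_0^\perp$. Contraction identifies it with $\mathsf C(0,V;\Lambda^q)\otimes\det V$.

By (F1), its only homology is $\mathcal P_q(V)$, in degree $n-q$. A simplex $P$ corresponds to
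$$h_q(P)=\sum_{F_q\subset\cdots\subset F_n=P}\operatorname{vol}(F_q)\,[\nu_{q+1}|\cdots|\nu_n]=\sum_{\dim F=q}\operatorname{vol}(F)\,h(\theta(F,P)).$$
This identifies $\pi_i\mathbf E$ and $\pi_0\mathbf D$.

The same flag formula computes the Hadwiger invariants of $[0,1]\times P$. Flags that start in $\{0\}\times P$ cancel those that start in $\{1\}\times P$, because exactly one normal changes sign. The remaining flags give $\sigma h_q(P)$.

(3) The complex $\operatorname{Bar}(\mathbf 1,\Lambda^0,\operatorname{Bar}(\Lambda,\det,\mathbf 1))(V)$ is indexed by decompositions
$$V=Y_c\perp\cdots\perp Y_1\perp X\perp T_1\perp\cdots\perp T_a,$$
with all $Y_i$ and $T_i$ nonzero. The coefficient is $\Lambda X\otimes\det T_1\otimes\cdots\otimes\det T_a$.

Put $U_i=T_{i+1}+\cdots+T_a$ and $U_i'=U_0+X+Y_1+\cdots+Y_i$. Wedge product then identifies this complex with $\bigoplus_j\mathsf T(F_V^j)$. By Theorem 3.1, $\mathbf N_{q,m}$ has no homology below degree $q+2m-1$. ∎

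### Proof of Theorem B(1)

Let $C$ be the cone of $\sigma:\mathbf O\to\mathbf O$. By (F3), its part $C_p$ of weight $p$ has no homology below degree $p$.

The cone of $\sigma$ on $\mathbf E$ is quasi-isomorphic to $\operatorname{Bar}(C,\mathbf O,\mathbf E)$. Filter $C$ by the submodules $C_{\ge p}$. The cone of $\mathbf E_{q,m}\to\mathbf E_{q+1,m}$ then acquires a finite filtration with graded pieces $C_p\otimes\mathbf N_{q+1-p,m}$.

By Lemma 4.1(3), each piece has $\pi_i=0$ for $i<p+(q-p)=q$. The long exact sequence gives the stated ranges. ∎

## 5. The stable calculation

Let $\mathcal I$ be the category of Euclidean vector spaces and isometric embeddings. Orthogonal sum gives products on the homology of $\mathcal I$ with coefficients in functors of $V$.

**Lemma 5.1.** The homology $H_*(\mathcal I;V^{\otimes_{\mathbb Q}r})$ vanishes for odd $r$. For $r=2m$ it is concentrated in degree zero, and products give an isomorphism
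$$\bigoplus_{\text{pairings of }\{1,\dots,2m\}}H_0(\mathcal I;V\otimes_{\mathbb Q}V)^{\otimes_{\mathbb Q}m}\cong H_0(\mathcal I;V^{\otimes_{\mathbb Q}2m}).$$
The inner product identifies $H_0(\mathcal I;V\otimes_{\mathbb Q}V)$ with $\mathbb R$.

*Proof.* Let $X_\bullet$ be the nerve of the additive group $\mathbb R^r$. Then $V\otimes X_\bullet$ is the nerve of $V^r$. Let $C_p\subseteq S^2X_p$ be the cone of positive semidefinite forms on $X_p^*$.

Pulling back the inner product gives a simplicial map $V\otimes X_\bullet\to C_\bullet$. Its fibre over $c\in C_p$ is the representable functor $\mathcal I(X_p^*/\operatorname{rad}c,V)$. Hence
$$\operatorname{hocolim}_{V\in\mathcal I}B(V^r)\simeq C_\bullet .$$
This equivalence takes orthogonal sum to addition.

The simplicial commutative monoid $C_\bullet$ is connected, since $C_0=0$. It is therefore equivalent to its degreewise group completion $S^2X_\bullet$ [Qu]. In characteristic zero, $S^2X_\bullet$ is a $K(\Lambda^2\mathbb R^r,2)$. We obtain a $GL_r(\mathbb Q)$-equivariant spectral sequence
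$$H_s\big(\mathcal I;\Lambda^t_{\mathbb Q}(V^r)\big)\Longrightarrow\operatorname{Sym}_{\mathbb Q}\big(\Lambda^2\mathbb R^r[2]\big).$$
Its edge map from the column $s=0$ is multiplicative. It degenerates, because rational scalars act on row $t$ by their $t$-th power.

Take the part on which a diagonal matrix acts by the product of its entries. On the left this is $H_*(\mathcal I;V^{\otimes_{\mathbb Q}r})$, in row $r$. On the right it lies in total degree $r$, and it is the direct sum over pairings of the corresponding products of generators. This proves the first two assertions.

For the last assertion, a reflection shows that $u\otimes w$ vanishes in $H_0$ when $u\perp w$. So $H_0$ is generated by the classes $[a,b]=ae\otimes be$, where $e$ is any unit vector. Taking $u=ae_1+abe_2$ and $w=be_1-e_2$ gives $[a,b]=[ab,1]$. Thus the inner product is an isomorphism. ∎

**Proposition 5.2.** There is an algebra isomorphism
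$$H_*(\mathcal I;\Lambda)\cong\operatorname{Sym}\Big(\bigoplus_{p\text{ odd}}\Omega^p[p]\Big),$$
in which the generators form $H_*(\mathcal I;\Lambda^2)$. For odd $p$, the natural map
$$\tau:\pi_{p-1}\mathbf S_1=H_p(O(2);\Lambda^2\mathbb R^2)\to H_p(\mathcal I;\Lambda^2)=\Omega^p$$
is surjective. For $p=1$ it is a nonzero constant multiple of $J$.

*Proof.* The standard complex computing $H_*(\mathcal I;V^{\otimes_{\mathbb Q}r})$ is a bounded-below complex of free $\mathbb R^{\otimes_{\mathbb Q}r}$-modules. So the quasi-isomorphisms of Lemma 5.1 survive base change along the multiplication map $\mathbb R^{\otimes_{\mathbb Q}r}\to\mathbb R$. It follows that odd real tensor powers have no homology, and that
$$H_*(\mathcal I;V^{\otimes2m})=\bigoplus_{\text{pairings}}H_*(\mathcal I;V\otimes V)^{\otimes m}.$$
Moreover, by the Hochschild–Kostant–Rosenberg theorem,
$$H_p(\mathcal I;V\otimes V)=\operatorname{Tor}_p^{\mathbb R\otimes_{\mathbb Q}\mathbb R}(\mathbb R,\mathbb R)=\Omega^p .$$

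Exchanging the two copies of $V$ induces the involution of $\operatorname{Tor}$ given by exchanging the factors of $\mathbb R\otimes_{\mathbb Q}\mathbb R$. This involution is multiplicative and equals $-1$ on $\Omega^1$. It therefore equals $(-1)^p$ on $\Omega^p$. Taking sign coinvariants for the symmetric groups gives the first assertion.

To compute $\tau$, use the skeleton of $\mathcal I$ whose morphisms are the matrices $g$ with $g^{\mathsf T}g=1$. Consider the formula
$$(g_1,\dots,g_p;\,w\otimes u)\mapsto\sum_{i_0,\dots,i_p}(g_p\cdots g_1w)_{i_p}\otimes(g_p)_{i_pi_{p-1}}\otimes\cdots\otimes(g_1)_{i_1i_0}\otimes u_{i_0},$$
with tensor products over $\mathbb Q$. Up to a sign in each degree, it is a chain map from the standard complex for $V\otimes_{\mathbb Q}V$ to the bar resolution of $\mathbb R$. It is $\mathbb R\otimes_{\mathbb Q}\mathbb R$-linear and covers the identity of $\mathbb R$.

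Up to a nonzero constant, the identification with $\Omega^p$ therefore sends this chain to $\langle g_p\cdots g_1w,\ dg_p\cdots dg_1\,u\rangle$.

For the rotation $g_\alpha$ through $\alpha$, we have $dg_\alpha=g_\alpha\, g_{\pi/2}\,d\alpha$. So for odd $p$, the class
$$(g_{\alpha_1}\wedge\cdots\wedge g_{\alpha_p})\otimes(e_1\wedge e_2)\in H_p(SO(2);\Lambda^2\mathbb R^2)$$
maps to a fixed nonzero multiple of $d\alpha_1\wedge\cdots\wedge d\alpha_p$. These forms span $\Omega^p$, since $d\alpha=dt/(1+t^2)$ for $t=\tan\alpha$.

Finally, an arc of length $\alpha$ has apartment class $(1-g_\alpha)[e_1|e_2]$. So it corresponds to $\pm g_\alpha\otimes(e_1\wedge e_2)\in H_1(O(2);\Lambda^2\mathbb R^2)$. This proves the assertion about $J$. ∎

Write $\mathbf M^\infty=\mathbf M/(\sigma-1)=\operatorname{colim}_q\mathbf M_{q,*}$, and define $\mathbf O^\infty$ and $\mathbf E^\infty$ in the same way. Then $H_*(\mathbf O^\infty)=H_*(O(\infty);\mathbb R)$.

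We have $\mathbf S_1=\mathbf A_1[1]$. Lift the subspace $Z$ of Theorem B to a graded space of cycles $\widetilde Z\subset\mathbf A_1$.

**Proposition 5.3.** Multiplication $\mathbf O^\infty\otimes\operatorname{Sym}(\widetilde Z)\to\mathbf M^\infty$ is a quasi-isomorphism.

*Proof.* Let $T$ be a functor from $\mathcal I$ to real vector spaces. The diagonal $\mathcal G\to\mathcal G\times\mathcal I$ induces
$$\operatorname{colim}_nH_*(O(n);T(\mathbb R^n))\to H_*(O(\infty);\mathbb R)\otimes H_*(\mathcal I;T).\tag{5}$$
This is a morphism of homological $\delta$-functors that commute with direct sums.

If $T$ is represented by $\mathbb R^a$, then $T(\mathbb R^n)=\mathbb R[O(n)/O(n-a)]$. By Shapiro's lemma, (5) is then the colimit of the maps $H_*(O(n-a))\to H_*(O(n))$, which is an isomorphism. Every $T$ is a quotient of a sum of representable functors. So (5) is always an isomorphism, by induction on the degree and the five lemma.

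Take $T=\Lambda$. The diagonal is monoidal, so we obtain an isomorphism of $H_*(\mathbf O^\infty)$-algebras
$$H_*(\mathbf M^\infty)\cong H_*(\mathbf O^\infty)\otimes H_*(\mathcal I;\Lambda).$$
On homology, the map in the proposition is thus a map of nonnegatively graded free modules over the connected algebra $H_*(\mathbf O^\infty)$. By Proposition 5.2 it is an isomorphism modulo the augmentation ideal. Hence it is an isomorphism. ∎

## 6. Proofs of the main results

### Proof of Theorem B(2)

Form the Koszul complex $\mathbf M^\infty\otimes\operatorname{Sym}(s\widetilde Z)$, where $s$ raises degree by one and $d(sz)=z$. By Proposition 5.3, its projection onto the part $m=0$, which is $\mathbf O^\infty$, is a quasi-isomorphism of $\mathbf M^\infty$-modules.

The bar filtration shows that tensoring with $\mathbf E^\infty$ over $\mathbf M^\infty$ preserves quasi-isomorphisms. We therefore obtain a quasi-isomorphism of algebras
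$$\big(\mathbf E^\infty\otimes\operatorname{Sym}(s\widetilde Z),\ d(sz)=z\big)\longrightarrow\mathbf O^\infty\otimes\mathbf S .$$
It equals $\mathbf D$ on $\mathbf E^\infty$ and kills $s\widetilde Z$.

In $\mathbf E^\infty$, each $z\in\widetilde Z$ is the boundary of the bar element $[z]$, with a suitable choice of sign. Replace the generators $sz$ by the cycles $[z]-sz$. The source becomes the tensor product of $\mathbf E^\infty$ with a free algebra having zero differential. The new generators map to the elements $[z]\in\mathbf S_1$, which represent $Z$. Taking homology proves the theorem. ∎

### Proof of Theorem A

Put $\mathcal E=\bigoplus_m\mathcal E_0(\infty,m)$. In degree $i=0$, Theorem B(2) says that $D$ embeds $\mathcal E$ in $\mathcal S$, and that
$$\mathcal S=D(\mathcal E)\otimes\operatorname{Sym}(Z_1)\tag{6}$$
is a polynomial algebra over $D(\mathcal E)$.

By Lemma 4.1(1), $J$ is the component $\mathcal S\to\mathcal S_1\otimes\mathcal S$ of the coproduct, followed by $J|_{\mathcal S_1}\otimes1$. It is therefore well defined and a derivation. By Proposition 5.2, it maps $Z_1$ isomorphically onto $\Omega^1$.

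Next we show that $JD=0$. The part of $\mathbf E$ with $m=1$ is the cone of $\mathbf O\otimes\mathbf A_1\to\mathbf M_{*,1}$, and $\mathbf D$ is its connecting map. So the image of $D_1$ dies in $H_1(\mathbf M_{*,1})$, and hence in $H_1(\mathcal I;\Lambda^2)$. This gives $JD_1=0$.

For general $m\ge1$, the edges of $\theta(F,P)$ correspond to the faces $G\supset F$ with $\dim G=\dim F+2$. Thus
$$JD_m(P)=\sum_{\operatorname{codim}G=2m-2}JD_1(G)\otimes\theta(G,P)=0 .$$

Consequently $J$ is the exterior derivative of the polynomial algebra (6) over $D(\mathcal E)$. Up to signs, $\Omega^\bullet\otimes\mathcal S$ is its de Rham complex. The algebraic Poincaré lemma gives an exact sequence
$$0\to\mathcal E\xrightarrow{D}\mathcal S\xrightarrow{J}\Omega^1\otimes\mathcal S\to\Omega^2\otimes\mathcal S\to\cdots.\tag{7}$$
This proves (4).

Now $\mathcal P(E^n)=\bigoplus_{q+2m=n,\,q\ge1}\mathcal E_0(q,m)$. By homogeneity, $D_m$ vanishes on every summand except $\mathcal E_0(n-2m,m)$. By Theorem B(1), the map
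$$\mathcal E_0(q,m)\to\mathcal E_0(\infty,m)\cong\ker(J|_{\mathcal S_m})$$
is surjective for $q\ge1$ and bijective for $q\ge2$.

If $n$ is even, every $q$ that occurs is at least $2$. Together with (F4), this proves (1).

If $n$ is odd, the same argument applies, except that injectivity is not obtained for $q=1$. The prism map commutes with each $D_m$, so the description of the kernel follows from (1). This proves (3).

For (2), Theorem B(1) shows that the prism map onto $\mathcal P(E^n)$ is surjective for even $n$. So a nonempty polytope $P$ satisfies
$$[P]=[[0,1]\times Q_1]-[[0,1]\times Q_2],\qquad \operatorname{vol}Q_1>\operatorname{vol}Q_2 .$$
Cut $Q_2$ along a sufficiently fine cubical grid and translate its pieces into distinct grid cubes inside $Q_1$. Let $Q$ be the closure of the remainder of $Q_1$. Then $[P]=[[0,1]\times Q]$, and (F4) applies. ∎

### Proof of Corollary C

(1) For $q\ge2$, the comodule in question is isomorphic to $\mathcal E$. The map $\mathbf D$ commutes with deconcatenation. The map $J$ is a right comodule map by coassociativity. So (7) is a resolution of $\mathcal E$ by cofree comodules. Its complex of primitives is $\Omega^\bullet$ with zero differential, where $\Omega^p$ has grading $m=p$. This complex computes the cobar cohomology.

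(2) Suppose that $n$ is even and $K_1(E^n)=0$. The surjection (2) and Theorem B(1) give $\mathcal E_1(\infty,m)=0$ for $2m<n$. By Theorem B(2), it follows that $\pi_1\mathbf S_m=Z_1\cdot\pi_1\mathbf S_{m-1}$ for $0<2m<n$. Since $\pi_1\mathbf S_0=0$, induction on $m$ finishes the proof. ∎
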